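\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[Harmonicity of asymptotically harmonic manifolds]{Asymptotically harmonic manifolds without focal points are harmonic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complete simply connected manifold without conjugate points whose horospheres all have the same constant mean curvature. We prove three results. (a) If $X$ has rank one, then the formula of Knieper and Peyerimhoff for the visibility measures and their solution of the Dirichlet problem at infinity hold without any curvature assumption. (b) If, in addition, the Ricci curvature is bounded below, then $X$ is Einstein, and $X$ is harmonic when its dimension is odd. (c) If $X$ has no focal points, for example if it is nonpositively curved, then $X$ is harmonic, in every dimension and with no assumption on the rank. Neither a compact quotient nor homogeneity is assumed.
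\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A manifold is \emph{harmonic} if its geodesic spheres have constant mean curvature. The same requirement for horospheres was first studied by Ledrappier \cite{Le}. The aim of this article is to show that in large classes of manifolds the condition on horospheres implies the condition on spheres.

Throughout, $(X,g)$ is complete, simply connected, of dimension $n\ge2$ and without conjugate points. For $v\in SX$ let $c_v$ be the geodesic with $c_v'(0)=v$, and let $b_v(x)=\lim_{t\to\infty}d(x,c_v(t))-t$ be its Busemann function. We write $U_v$ and $S_v$ for the unstable and stable Jacobi tensors along $c_v$ with $U_v(0)=S_v(0)=\id$, and put
$$U(v)=U_v'(0),\qquad S(v)=S_v'(0)=-U(-v),\qquad D(v)=U(v)-S(v)\ge0 .$$
Let $A_v$ be the orthogonal Jacobi tensor with $A_v(0)=0$ and $A_v'(0)=\id$. The volume density $\Theta(x,y)=\det A_v(r)$, where $x=c_v(0)$ and $y=c_v(r)$, is symmetric in $x$ and $y$. The manifold $X$ is harmonic if and only if $\Theta(x,\cdot)$ is radial about $x$ for every $x$.

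\begin{dfn}
$X$ is \emph{asymptotically harmonic} if $\tr U(v)$ equals a constant $h\ge0$ on $SX$. It has \emph{rank one} if $\det D(v)>0$ for some $v\in SX$.
\end{dfn}

The known examples are the Euclidean spaces, the rank one symmetric spaces of noncompact type and the Damek--Ricci spaces. All of them are harmonic. Classification results exist in three situations.
\begin{itemize}
\item If $X$ has a compact quotient and negative curvature, it is symmetric by \cite{FL,BFL,BCG}. Zimmer \cite{Zi} extended this to compact quotients of rank one or without focal points.
\item If $X$ is homogeneous and Einstein, it is one of the known examples by Heber \cite{He}.
\item In dimension three, $X$ has constant curvature \cite{HKS,SS,KNP}.
\end{itemize}
For general $X$, Castillon and Sambusetti \cite{CS} determined the visibility and harmonic measures in pinched negative curvature. Knieper and Peyerimhoff assumed that $R$ and $\nabla R$ are bounded. They showed that $\det D$ is constant and that rank one is equivalent to Gromov hyperbolicity \cite{KP1}. In rank one they then computed the visibility measures and solved the Dirichlet problem at infinity \cite[Theorems 1.4 and 1.5]{KP2}.

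In Sections \ref{s:bus}--\ref{s:vis} we remove both curvature bounds from these two theorems. Let $X(\infty)$ be the set of asymptote classes of geodesic rays, with the cone topology. The \emph{visibility measure} $\mu_p$ is the image of the normalized volume of $S_pX$ under $v\mapsto c_v(\infty)$. We write $b_{q,\xi}=b_v$ if $v\in S_qX$ and $c_v(\infty)=\xi$.

\begin{theorem}\label{t:A}
On every asymptotically harmonic manifold $X$ the function $\det D$ is constant. If $X$ has rank one, then $X$ is Gromov hyperbolic and
$$\frac{d\mu_p}{d\mu_q}(\xi)=e^{-h\,b_{q,\xi}(p)}\qquad(p,q\in X).$$
Moreover, for $f\in C(X(\infty))$, the function $x\mapsto\int f\,d\mu_x$ is the unique harmonic function with boundary values $f$.
\end{theorem}

Sections \ref{s:reg}--\ref{s:ein} pass from the geometry at infinity to the local geometry. The next theorem applies, in particular, to all manifolds treated in \cite{KP2}.

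\begin{theorem}\label{t:B}
Let $X$ be a rank one asymptotically harmonic manifold with Ricci curvature bounded below. Then $X$ is Einstein. If $n$ is odd, then $X$ is harmonic. If $n$ is even, then at every point the volume density in normal coordinates has a radial Taylor polynomial of order $n$.
\end{theorem}

Our main result is proved in Sections \ref{s:rank} and \ref{s:harm}. For harmonic manifolds, its assertion about the rank is due to Knieper \cite{Kn}.

\begin{theorem}\label{t:C}
Every asymptotically harmonic manifold without focal points is harmonic. It is flat if $h=0$ and has rank one if $h>0$.
\end{theorem}

Heber \cite{He} proved that a simply connected homogeneous asymptotically harmonic Einstein manifold is flat, rank one symmetric or a Damek--Ricci space. Nikolayevsky \cite{Ni} proved that harmonic $5$-manifolds have constant curvature. Together with our theorems this gives the following corollary. Part (a) settles the homogeneous negatively curved case, which is recorded as open in \cite{CS}.

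\begin{cor}
Let $X$ be asymptotically harmonic.
\begin{itemize}
\item[(a)] If $X$ is homogeneous, and has rank one or no focal points, then it is flat, a rank one symmetric space or a Damek--Ricci space.
\item[(b)] If $n=5$, $X$ has rank one and $\Ric$ is bounded below, then $X$ is a real hyperbolic space.
\end{itemize}
\end{cor}

We do not prove that \emph{every} asymptotically harmonic manifold is harmonic. The cases left open have focal points and, in addition, higher rank, or even dimension, or Ricci curvature unbounded below.

\section{Busemann functions and divergence of geodesics}\label{s:bus}

From now on $X$ is asymptotically harmonic, $\rho=h/2$, and $o\in X$ is a reference point. Positive constants $C$ and $\delta$ may change from line to line. The first lemma is known (see \cite{He,Zi,KP1}); we include the short proof.

\begin{lemma}\label{l:bus}
The tensor $U$ is continuous. If $d(o,y_j)\to\infty$, then a subsequence of $d(y_j,\cdot)-d(y_j,o)$ converges in $C^2_{loc}$. Each limit $b$ is smooth and satisfies $|\nabla b|=1$, $\Delta b=h$, and $\nabla^2b=U(\nabla b)$ on $(\nabla b)^\perp$. For $q\in X$ and $w=-\nabla b(q)$ we have $b-b(q)=b_w$.
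\end{lemma}

\begin{proof}
As $t\to\infty$, the Hessian of $d(c_w(-t),\cdot)$ at $c_w(0)$ decreases to $U(w)$ on $w^\perp$. Its trace decreases to the constant $h$. By Dini's theorem the traces converge locally uniformly in $w$, hence so do the Hessians. This proves all but the last assertion.

Gradient lines of $b$ are geodesics, so $b(c_w(t))=b(q)-t$. Therefore $b-b(q)\le b_w$, with equality at $q$. Since $b_w$ is itself such a limit up to a constant, the difference is harmonic. It vanishes by the maximum principle.
\end{proof}

Let $\partial X$ be the set of these limits, written $b_\xi$ for $\xi\in\partial X$, and let $\overline X=X\cup\partial X$ be the horofunction compactification. By the lemma, $\xi\mapsto-\nabla b_\xi(p)$ is a homeomorphism $\partial X\to S_pX$ for each $p$. A divergent sequence converges to $\xi$ exactly when its directions seen from $p$ converge to $-\nabla b_\xi(p)$.

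Put $\kappa=\det D$. This function is continuous and even. It is invariant under the geodesic flow $\phi^t$ \cite{HKS}, because $S_v(t)^*D(\phi^tv)U_v(t)=D(v)$ and $\det U_v(t)=e^{ht}=1/\det S_v(t)$. Along $c_v$ we write
$$\beta(t)=\tr(A_v'A_v^{-1})(t)-h .$$
Thus $\beta=\Delta r-h\ge0$, where $r$ is the distance from $c_v(0)$.

Under curvature bounds, estimates like the following appear in \cite{Bo,KP1}.

\begin{lemma}\label{l:exp}
Let $\kappa(v)\ge\kappa_0>0$. With $C,\delta$ depending only on $n,h,\kappa_0$, we have for $x\perp v$:
\begin{itemize}
\item[(a)] $|U_v(t')x|\le Ce^{-\delta(t-t')}|U_v(t)x|$ for all real $t'\le t$;
\item[(b)] $\beta(t)\le Ce^{-\delta t}$ and $|e^{-ht}\det A_v(t)-1/\kappa(v)|\le Ce^{-\delta t}$ for $t\ge1$;
\item[(c)] $|A_v(t')x|\le Ce^{-\delta(t-t')}|A_v(t)x|$ for $1\le t'\le t$, and $C^{-1}t|x|\le|A_v(t)x|\le Ct|x|$ for $0\le t\le2$.
\end{itemize}
\end{lemma}

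\begin{proof}
Since $D\ge0$ and $\tr D=2h$, we have $2\delta\le D\le2h$ along $c_v$. Let $B$ be $U_v$ or $A_v$, and put $J=Bx$ and $E=B'B^{-1}-S(\phi^tv)$. The Riccati equation gives
\begin{equation}\label{e:lyap}
\langle EJ,J\rangle'=|EJ|^2 .
\end{equation}
For $B=U_v$ we have $E=D$. This proves (a), and shows that $U_v^{\pm1}$ is bounded on $[0,2]$.

Next, $A_v=U_vI$ with $I(t)=\int_0^t(U_v^*U_v)^{-1}$, and $I(\infty)=D(v)^{-1}$; see \cite[Lemma 2.1]{KP2}. Hence $e^{-ht}\det A_v=\det I$ and $\beta=\tr(I^{-1}I')$. As $I'$ decays exponentially and is comparable to $\id$ on $[0,2]$, we obtain (b) and the second part of (c).

For $B=A_v$, the tensor $E-D$ is nonnegative with trace $\beta$. So $2\delta\le E\le C$ for $t\ge1$, and \eqref{e:lyap} gives the first part of (c).
\end{proof}

\section{The determinant of $D$ is constant}\label{s:det}

The proof in \cite{KP1} compares second fundamental forms at distant points, which needs curvature bounds. We compare volumes of thin tubes instead. Conservation laws for intersections of horospheres, like the one in Step 2, were studied by Kim and Park \cite{KiPa}.

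\begin{prop}\label{p:det}
The function $\kappa$ is constant. If $\kappa>0$, then every $\xi\in\partial X$ has a neighbourhood all of whose points are joined by geodesics to one common point of $\partial X$.
\end{prop}

\begin{proof}
We may assume that there is a geodesic $c$ with $\kappa(c')>0$. Put $b_\pm=b_{\pm c'(0)}$ and $F=b_++b_-\ge0$, and let $\Phi_t$ be the flow of $\nabla b_-$. It identifies $X$ with $\R\times\{b_-=0\}$, with metric $dt^2+g_t$. Choose a closed intrinsic ball $K$ about $c(0)$ in $\{b_-=0\}$ on which $\kappa(\nabla b_-)>0$. Over $K$ we have $g_{t'}\le Ce^{-2\delta(t-t')}g_t$ for $t'\le t$.

\smallskip\noindent\emph{Step 1. There is $t_0$ such that, if $y=\Phi_tx$ with $b_-(x)=0$, $t\ge t_0$ and $F(y)<1$, then $x\in K$ and}
\begin{equation}\label{e:tube}
d(\Phi_{t'}x,c(t'))\le Ce^{-\delta(t-t')}\qquad(0\le t'\le t-1).
\end{equation}
For large $T$, the segment $\gamma$ from $y$ to $c(T)$ has length less than $T-t+1$. Hence $b_-(\gamma(\sigma))\ge t+\sigma-1$. Project $\gamma$ to $\{b_-=0\}$. While the projection lies in $K$, its $g_{t'}$-speed is at most $Ce^{-\delta(t+\sigma-1-t')}$. Follow it backwards from its endpoint $c(0)$. The case $t'=0$ shows that it cannot leave $K$ if $t$ is large. Integration then gives \eqref{e:tube}.

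If $F(y)=0$, then $\nabla F(y)=0$, so $F$ vanishes on the whole orbit $\Phi_ty$. Letting $t\to\infty$ in \eqref{e:tube}, we see that $F$ vanishes only on $c$. Thus $c$ is the only geodesic with its two endpoints.

\smallskip\noindent\emph{Step 2.} Let $0<\ve<\min(1,1/h)$ and $t\ge t_0$. The set $T_t=\{F<\ve,\ b_-=t\}$ is relatively compact; let $\alpha(t)$ be its area. The field $\nabla b_--\nabla b_+$ is divergence free and orthogonal to $\nabla F$. Hence its flux
$$\Psi(\ve)=\int_{T_t}\bigl(1-\langle\nabla b_+,\nabla b_-\rangle\bigr)$$
does not depend on $t$. The Hessian of $F$ along $c$ is $D$. Evaluating at $t=t_0$ gives
\begin{equation}\label{e:flux}
\Psi(\ve)\sim c_n\,\ve^{(n-1)/2}\kappa(c')^{-1/2}\qquad(\ve\to0),
\end{equation}
with a dimensional constant $c_n>0$.

Clearly $\Psi\le2\alpha$. The function $a(t)=\int_{T_t}(\ve-F)$ satisfies $0\le a\le\ve\alpha$ and, almost everywhere,
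$$a'=ha-\int_{T_t}\bigl(1+\langle\nabla b_+,\nabla b_-\rangle\bigr)=ha-2\alpha+\Psi\le\Psi-(2-h\ve)\alpha .$$
Therefore all limit points of $T^{-1}\vol\{F<\ve,\ t_0<b_-<T\}$ as $T\to\infty$ lie in $[\Psi/2,\ \Psi/(2-h\ve)]$.

\smallskip\noindent\emph{Step 3.} Let $\tilde c$ be a gradient line of $-b_+$ starting on $\{b_+=0\}$ close to $c(0)$, and mark its data with a tilde. Then $\tilde b_+=b_+$, and $d(c(t),\tilde c(t))\to0$ by Lemma \ref{l:exp}(a). For $y=\Phi_tx\in T_t$, \eqref{e:tube} gives
$$t-1\le-b_+(y)\le\tilde b_-(y)\le\tfrac t2+d(\tilde c(\tfrac t2),\Phi_{t/2}x)+\tfrac t2=t+o(1),$$
uniformly as $t\to\infty$. So if $\ve'>\ve$, the set $T_t$ lies in $\{\tilde F<\ve',\ |\tilde b_--t|\le1\}$ for large $t$. Step 2 yields $\Psi(\ve)/2\le\tilde\Psi(\ve')/(2-h\ve')$. Let $\ve\to0$ with $\ve'/\ve$ fixed, and then let $\ve'/\ve\to1$. By \eqref{e:flux} we get $\kappa(\tilde c')\le\kappa(c')$. By symmetry, equality holds.

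\smallskip\noindent\emph{Step 4.} Put $\kappa_0=\kappa(c')$, and let $Z$ be the closed set of $\xi$ with $\kappa(\nabla b_\xi)\equiv\kappa_0$ on $X$. By Step 3, flow invariance and connectedness of $X$, both endpoints of any geodesic with $\kappa=\kappa_0$ lie in $Z$.

For $\eta\in Z$, send $x\in\{b_\eta=0\}$ to the forward endpoint of the gradient line of $b_\eta$ through $x$. This map is continuous, takes values in $Z$, and is injective by Step 1. Its image is open by invariance of domain. Every point of $Z$ lies in such an image. Hence $Z$ is open, and $Z=\partial X$.
\end{proof}

\section{Visibility measures and the Dirichlet problem at infinity}\label{s:vis}

Let $X$ have rank one. Then $h>0$, and Lemma \ref{l:exp} holds uniformly on $SX$. We use the Gromov product $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$. It extends continuously to $y=\xi\in\partial X$ by $(x|\xi)_p=\frac12(d(p,x)-b_\xi(x)+b_\xi(p))$.

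\begin{lemma}\label{l:ang}
$X$ is Gromov hyperbolic, and for $x\in X\setminus\{p\}$, $y\in\overline X\setminus\{p\}$,
\begin{equation}\label{e:ang}
\angle_p(x,y)\le Ce^{-\delta(x|y)_p}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $y\in X$ and $(x|y)_p\ge1$. Let $\gamma$ be the segment from $x$ to $y$, and put $\sigma_0=d(p,x)-(x|y)_p$. The triangle inequality gives $d(p,\gamma(\sigma))\ge(x|y)_p+|\sigma-\sigma_0|$. By Lemma \ref{l:exp}(c), the radial projection of $\gamma$ to the sphere of radius $t\in[1,(x|y)_p]$ about $p$ has length at most $Ce^{-\delta((x|y)_p-t)}$. So geodesic triangles are uniformly thin. The case $t=1$ gives \eqref{e:ang}.
\end{proof}

Rays with the same limit in $\partial X$ are asymptotic, by Lemma \ref{l:exp}(a) and connectedness of horospheres. Distinct rays from one point diverge, by \eqref{e:ang}. Thus $\partial X=X(\infty)$, and $\overline X$ carries the cone topology.

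\begin{proof}[Proof of Theorem \ref{t:A}]
It remains to prove the last two assertions. Let $f\in C(\overline X)$, and let $\chi\in C_c(\R)$ have integral one. Consider the limit as $R\to\infty$ of
$$\frac{\kappa}{\vol S^{n-1}}\int_X f(y)\,\chi(d(p,y)-R)\,e^{-hd(p,y)}\,dy .$$
In polar coordinates about $p$, Lemma \ref{l:exp}(b) shows that it equals $\int f\,d\mu_p$. In polar coordinates about $q$ it equals $\int fe^{-hb_{q,\xi}(p)}d\mu_q$, because $d(p,c_v(r))-r\to b_v(p)$ uniformly in $v\in S_qX$. This proves the formula for $d\mu_p/d\mu_q$.

We conclude as in \cite{KP2}. Since $e^{-hb_\xi}$ is harmonic, so is $x\mapsto\int f\,d\mu_x=\int fe^{-hb_\xi(x)}d\mu_o$. If $\angle_o(x,\xi)\ge\alpha>0$, then \eqref{e:ang} gives $b_\xi(x)\ge d(o,x)-C_\alpha$. Hence the probability measures $\mu_x$ converge weakly to the Dirac measure at $\xi_0$ as $x\to\xi_0$. Uniqueness follows from the maximum principle.
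\end{proof}

\section{Analyticity and bounded geometry}\label{s:reg}

\begin{lemma}\label{l:reg}
Suppose that every unit tangent vector of a Riemannian manifold is a value of $\nabla b$ for some function $b$ with $|\nabla b|=1$ and $\Delta b=h$. Then the metric and these functions are real analytic.

If $X$ is asymptotically harmonic with $\Ric$ bounded below, then $\nabla^kR$ and $\nabla^{k+1}b_\xi$ are bounded on $X$ for each $k\ge0$, uniformly in $\xi$.
\end{lemma}

\begin{proof}
Bochner's formula gives
\begin{equation}\label{e:ric}
\Ric(\nabla b,\nabla b)=-|\nabla^2b|^2 .
\end{equation}
Choose $n(n+1)/2$ such functions $b_a$ whose gradients at a given point are $e_i$ and $(e_i+e_j)/\sqrt2$, for an orthonormal basis $(e_i)$. Near that point, \eqref{e:ric} expresses $\Ric$ as an analytic function of $g$, of $P=(db_a)_a$, and of their first derivatives.

In harmonic coordinates, $\Ric_{lm}+\frac12g^{jk}\partial_j\partial_kg_{lm}$ is an analytic function of $g$ and $\partial g$, and $g^{jk}\partial_j\partial_kb_a=h$. Differentiating the last equation, we obtain an elliptic system
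$$g^{jk}\partial_j\partial_k(g,P)=\mathcal Q(g,P,\partial g,\partial P)$$
with $\mathcal Q$ analytic. Smooth solutions of analytic elliptic systems are analytic \cite{Mor}.

If $\Ric$ is bounded below, it is bounded, by \eqref{e:ric}. The injectivity radius of $X$ is infinite. By Anderson \cite{An}, these two properties give harmonic coordinates on balls of a fixed radius in which $g$ and $g^{-1}$ are uniformly bounded in $C^{1,\alpha}$. Schauder estimates then bound $db_\xi$ in $C^{1,\alpha}$. So the system is valid on balls of a fixed radius, and iterated Schauder estimates bound all derivatives.
\end{proof}

For a Busemann function $b$, the flow of $\nabla b$ identifies $X$ with $\R\times\HH$, where $\HH=\{b=0\}$. The metric becomes $d\tau^2+g_\tau$ and the volume element $e^{h\tau}d\tau\,dA$, with $dA$ the area element of $\HH$. Put
$$B=\partial_\tau(g_\tau^{-1}),\qquad B^{(k)}=\partial_\tau^kB .$$
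These map covectors of $\HH$ to vectors, and $B$ corresponds to $-2\nabla^2b$.

\begin{lemma}\label{l:fin}
If $X$ has rank one and $\Ric$ is bounded below, there are $K$ and $C$ such that $|\theta|\le C\sum_{k<K}|B^{(k)}\theta|$ for all $\tau$ and all $\theta\in T^*\HH$. Norms are taken with respect to $g_\tau$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{l:reg} we can pass to a smooth pointed limit of $X$, along with its Busemann functions. The limit satisfies the hypothesis of Lemma \ref{l:reg}. It contains a unit covector $\theta$ for which all derivatives of $\tau\mapsto|\theta|^2_{g_\tau}$ vanish at one point. This function is analytic, hence constant. But it decays exponentially, because Lemma \ref{l:exp}(a) passes to the limit.
\end{proof}

\section{Hadamard coefficients and Green functions at infinity}\label{s:had}

In this section and the next, $X$ has rank one and Ricci curvature bounded below. We consider functions of two points $(x,y)$ with $r=d(x,y)\ge1$. Derivatives act on $y$, and all bounds are uniform in $x$. A tensor is $O_\infty(r^{-2})$ if it and each of its covariant derivatives are $O(r^{-2})$. Let $\mathcal S$ be the algebra of bounded functions $f$ with $df=O_\infty(r^{-2})$.

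\begin{lemma}\label{l:trans}
\begin{itemize}
\item[(a)] Each $\nabla^kr$, $k\ge1$, is bounded. Each $\nabla^k\beta$, $k\ge0$, decays exponentially.
\item[(b)] Suppose that $f$ and its derivatives are bounded on $1\le r\le2$, and that $\partial_rf=O_\infty(r^{-2})$. Then $f\in\mathcal S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T$ be a covariant tensor, and let $\dot T$ be its Lie derivative along $\partial_r$. Evaluate $T$ on fields which are either $\partial_r$ or Jacobi fields $A_v(t)e$, with at least one of the latter kind. These fields commute with $\partial_r$, so Lemma \ref{l:exp}(c) gives
\begin{equation}\label{e:trans}
|T|(r)\le|T(\partial_r,\dots,\partial_r)|+Ce^{-\delta r}|T|(1)+C\int_1^re^{-\delta(r-t)}|\dot T|(t)\,dt .
\end{equation}

(a) The Hessian of $r$ is bounded, because $U$ and $\beta$ are. For $k\ge3$, differentiate $|\nabla r|^2=1$ $k$ times and commute derivatives. This expresses the Lie derivative of $\nabla^kr$ polynomially in $\nabla^jr$, $j<k$, and in the curvature and its derivatives. The purely radial component of $\nabla^kr$ vanishes. So \eqref{e:trans} bounds $\nabla^kr$ by induction. Interpolation on unit balls with Lemma \ref{l:exp}(b) gives the claim for $\beta$.

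(b) By (a), the Lie derivative of $\nabla^kf$ is $\nabla^k\partial_rf$ plus a combination of $\nabla^jf$, $1\le j<k$, with bounded coefficients. The purely radial component is $\partial_r^kf$. Apply \eqref{e:trans} and induction.
\end{proof}

\begin{lemma}\label{l:const}
If $f(x,y)=f(y,x)$ and $|\nabla f|\le Cr^{-2}$ for $r\ge2$, then $f=\bar f+O(1/r)$ for a constant $\bar f$.
\end{lemma}

\begin{proof}
Integrate along rays from $x$. We get $f(x,y)=\bar f(x,\xi)+O(1/r)$, where $\xi$ is the endpoint of the ray through $y$, and $\bar f(x,\cdot)$ is continuous. In particular $f(x,y)\to\bar f(x,\xi)$ whenever $y\to\xi$. By symmetry the gradient of $f$ in $x$ tends to zero, so $\bar f(x,\xi)=\bar f(\xi)$ is independent of $x$.

If a geodesic $c$ joins $\eta$ to $\xi$, then $f(c(-t),c(t))$ converges both to $\bar f(\xi)$ and to $\bar f(\eta)$. By Proposition \ref{p:det}, $\bar f$ is locally constant, hence constant.
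\end{proof}

Put $\Theta_0=r^{1-n}\Theta$. The Hadamard coefficients of $\Delta+\rho^2$ are the smooth functions $u_l$ on $X\times X$ determined by
\begin{equation}\label{e:had}
v_l=r^l\Theta_0^{1/2}u_l,\qquad v_0=1,\qquad\partial_rv_l=r^{l-1}\Theta_0^{1/2}(\Delta+\rho^2)u_{l-1}.
\end{equation}
They are symmetric near the diagonal by Moretti's theorem \cite{Mo}. Here they are analytic, so they are symmetric everywhere.

\begin{prop}\label{p:had}
Each $v_l$ lies in $\mathcal S$, and converges uniformly to a constant as $r\to\infty$.
\end{prop}

\begin{proof}
Let $\Lambda=e^{-hr}\Theta$. Since $\partial_r\log\Lambda=\beta$, we have $\Lambda^{\pm1/2}\in\mathcal S$. Suppose $v_{l-1}\in\mathcal S$, and put $m=\frac{n+1}2-l$. Then \eqref{e:had} reads
$$\partial_rv_l=\Lambda^{1/2}r^{-m}(\Delta-h\partial_r-\rho\beta)\bigl(r^m\Lambda^{-1/2}v_{l-1}\bigr).$$
We have $(\Delta-h\partial_r)r^m=m(m-1)r^{m-2}+m\beta r^{m-1}$, so the right side is $O_\infty(r^{-2})$. Hence $v_l\in\mathcal S$, and Lemma \ref{l:const} applies.
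\end{proof}

The next result is needed only in Section \ref{s:harm}. Let $G_s$ be the minimal positive Green function of $-\Delta+s(s-h)$.

\begin{prop}\label{p:green}
For each sufficiently large real $s$, the function $w=e^{sr}G_s$ converges uniformly to a constant $\gamma(s)$ as $r\to\infty$.
\end{prop}

\begin{proof}
The function $G_s$ is uniformly bounded on $r=1$, by Harnack's inequality and $\int G_s\le1/(s(s-h))$. Since $\beta\ge0$, the function $e^{-sr}$ is a supersolution. So $w$ is bounded for $r\ge1$, and $\nabla w$ is bounded for $r\ge2$. With $\mathcal L=\Delta-2s\partial_r$ we have $\mathcal Lw=s\beta w$.

Let $\Phi_t$ be the radial flow, and define a metric on covectors by $Q=\int_0^T\Phi_t^*g^{-1}dt$. It is equivalent to $g^{-1}$ and has bounded derivatives. By Lemma \ref{l:exp}(c) we can fix $T$ so that its Lie derivative $\dot Q=\Phi_T^*g^{-1}-g^{-1}$ satisfies
$$\dot Q(dw,dw)\le-\tfrac12\bigl(|\nabla w|^2-(\partial_rw)^2\bigr).$$
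For $\psi=Q(dw,dw)$, Bochner's computation gives
$$\mathcal L\psi\ge C^{-1}|\nabla^2w|^2-C|\nabla w|^2-2s\dot Q(dw,dw)+2Q(d(s\beta w),dw),$$
with $C$ independent of $s$. Moreover $n|\nabla^2w|^2\ge(\Delta w)^2\ge2s^2(\partial_rw)^2-s^2\beta^2w^2$. Hence $\mathcal L\psi\ge\psi-C_se^{-\delta r}$ for $r\ge2$, if $s$ is large.

For small $\delta'\in(0,\delta)$ we have $\mathcal Le^{-\delta'r}\le\frac12e^{-\delta'r}$, and $\mathcal Lr<0$. The maximum principle gives $\psi\le C'e^{-\delta'r}+\ve r$ for every $\ve>0$, with $C'$ independent of $\ve$. So $\nabla w$ decays exponentially, and Lemma \ref{l:const} applies.
\end{proof}

\section{Spherical functions and the Einstein condition}\label{s:ein}

Write $s=\rho+z$, and define
$$\varphi_s(x)=\int_{\partial X}e^{-sb_\xi(x)}d\mu_o(\xi),\qquad\text{so that}\quad(\Delta+\rho^2-z^2)\varphi_s=0 .$$
We compare $\varphi_s$ with Hadamard's parametrix (cf.\ \cite[\S17.4]{Ho}). Let $\nu=n/2-1$, let $I_\nu,K_\nu$ be the modified Bessel functions, and put
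$$F_l^+=\Bigl(-\frac r{2z}\Bigr)^l(zr)^{-\nu}I_{\nu-l}(zr),\qquad F_l^-=\Bigl(\frac r{2z}\Bigr)^l(zr)^{-\nu}K_{\nu-l}(zr).$$
The power series of $I_{\nu-l}$ gives
$$F_l^+=\sum_{j\ge0}c_{l,j}z^{2j-2l}r^{2j},\qquad c_{l,j}=\frac{(-1)^l2^{-\nu-2j}}{j!\,\Gamma(\frac n2-l+j)} .$$
Let $[f]_k$ denote the homogeneous term of degree $k$ in the Taylor series of $f$ in normal coordinates at $o$.

\begin{prop}\label{p:formal}
For each $k\ge0$ we have the identity of formal Laurent series in $1/z$
\begin{equation}\label{e:formal}
\sum_{l,j\ge0}c_{l,j}z^{2j-2l}r^{2j}[u_l(o,\cdot)]_{k-2j}=\Bigl(\sum_{l\ge0}c_{l,0}u_l(o,o)z^{-2l}\Bigr)[\varphi_{\rho+z}]_k .
\end{equation}
\end{prop}

\begin{proof}
Fix $N>n$, let $z\ge1$, and put $H^\pm=\sum_{l\le N}u_lF_l^\pm$. Both families $F_l=F_l^\pm$ satisfy
$$F_l'=-\tfrac r2F_{l-1},\qquad F_l''+\tfrac{n-1}rF_l'-z^2F_l=-lF_{l-1}.$$
By \eqref{e:had} the sum telescopes. With $E^\pm=F_N^\pm\,(\Delta+\rho^2)u_N$,
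$$(\Delta+\rho^2-z^2)H^+=E^+,\qquad(\Delta+\rho^2-z^2)H^-=E^--(2\pi)^{n/2}z^{2-n}\delta_x .$$

Put $m_+=e^{(z-\rho)r}$ and $m_-=(1+r^{1-n})e^{-(z+\rho)r}$. The standard bounds for Bessel functions give
$$|F_l^\pm|\le Cz^{-2l}(1+zr)^{l-(n-1)/2}e^{\rho r}m_\pm .$$
By Proposition \ref{p:had} and \eqref{e:had}, $u_l=O\bigl((1+r)^{(n-1)/2-l}e^{-\rho r}\bigr)$, and $(\Delta+\rho^2)u_l$ is smaller by a factor $(1+r)^{-2}$. So, with $C$ independent of $z$,
\begin{equation}\label{e:err}
|H^\pm|\le Cm_\pm,\qquad|E^\pm|\le Cz^{-N}(1+r)^{-2}m_\pm .
\end{equation}
Proposition \ref{p:had} and Lemma \ref{l:exp}(b) also give constants $\gamma_\pm(z)$, \emph{independent of the pole and of the direction}, such that for fixed $z$ and $r\to\infty$
$$H^\pm=e^{(\pm z-\rho)r}(\gamma_\pm+o(1)),\qquad\nabla H^\pm=e^{(\pm z-\rho)r}\bigl((\pm z-\rho)\gamma_\pm\nabla r+o(1)\bigr).$$

Let $d(o,x)\le1/z$. Apply Green's formula to $H^+(o,\cdot)$ and $H^-(x,\cdot)$ on the ball $B_R(o)$. On its boundary we have, uniformly in $v\in S_oX$,
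$$d(x,c_v(R))-R\to b_v(x),\qquad e^{-hR}\Theta(o,c_v(R))\to1/\kappa ,$$
and the gradients of the two distance functions approach each other by \eqref{e:ang}. Hence the boundary integral converges to
$$2z\gamma_+\gamma_-\kappa^{-1}\vol(S^{n-1})\,\varphi_s(x).$$
By \eqref{e:err}, the volume integrals of $E^+H^-$ and $E^-H^+$ are at most $Cz^{-N}\int_0^\infty(1+r)^{-2}dr$. Therefore $H^+(o,x)$ equals a multiple of $\varphi_s(x)$, with a factor independent of $x$, up to $O(z^{n-2-N})$. Evaluating at $x=o$ identifies the factor, and we obtain
$$H^+(o,x)-H^+(o,o)\varphi_s(x)=O(z^{n-2-N})\qquad(d(o,x)\le1/z).$$

Substitute $x=\exp_o(y/z)$ with $|y|\le1$. Each $y$-derivative of the left side is bounded uniformly in $z$. By interpolation, each derivative at $y=0$ is $O(z^{(n-2-N)/2})$. Since $N$ is arbitrary, \eqref{e:formal} follows.
\end{proof}

The term $[\varphi_{\rho+z}]_k$ is a polynomial in $z$. By \eqref{e:formal} it is even. Since $\varphi_s$ is analytic on $X$, we conclude that
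\begin{equation}\label{e:even}
\varphi_{\rho+z}=\varphi_{\rho-z}\qquad(z\in\mathbb C).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:B}]
Call a homogeneous polynomial \emph{radial} if it is invariant under $O(n)$, and give $[u_l]_k=[u_l(o,\cdot)]_k$ the weight $2l+k$. On the left of \eqref{e:formal}, the coefficient of $z^{-2p}$ involves only terms of weight $2p+k$.

We show by induction on $m$ that all terms of weight $m$ are radial. We do this for all $m$ if $n$ is odd, and for $m\le n$ if $n$ is even. The case $m=0$ is trivial. Suppose the claim holds for weights less than $m$, and let $1\le k\le m$.

On the left of \eqref{e:formal}, all positive powers of $z$ have radial coefficients. The first factor on the right has the nonzero constant term $c_{0,0}$. So the image of $[\varphi_{\rho+z}]_k$ modulo radial polynomials contains no positive power of $z$. Being a polynomial in $z$, it is independent of $z$. It vanishes at $z=-\rho$, because $\varphi_0\equiv1$. Hence both sides of \eqref{e:formal} are radial for all $k\le m$.

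Now let $2p+k=m$ with $k\ge1$. The coefficient of $z^{-2p}$ shows that
$$c_{p,0}[u_p]_k+\sum_{j\ge1}c_{p+j,j}\,r^{2j}[u_{p+j}]_{k-2j}$$
is radial. Here $c_{p,0}\ne0$, since either $n$ is odd or $p<n/2$. Terms of degree zero are radial, so induction on $k$ shows that $[u_p]_k$ is radial. This completes the induction on $m$.

Recall that $u_0=\Theta_0^{-1/2}$ and that $o$ is arbitrary. If $n$ is odd, the Taylor series of $\Theta_0(o,\cdot)$ is radial, so $X$ is harmonic by analyticity. If $n$ is even, it is radial up to order $n$. The quadratic term is $-\frac16\Ric$, so $X$ is Einstein by Schur's lemma when $n\ge3$. For $n=2$, \eqref{e:ric} gives constant curvature $-h^2$.
\end{proof}

\section{The rank of manifolds without focal points}\label{s:rank}

From now on $X$ has no focal points. Then $U\ge0$ \cite{Es}, so Busemann functions are convex. Since $\tr U=h$, \eqref{e:ric} gives $\Ric\ge-h^2$, and Lemma \ref{l:reg} applies. If $h=0$, then $U=0$, and $X$ is flat by the Riccati equation.

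\begin{prop}\label{p:rank}
If $h>0$, then $X$ has rank one.
\end{prop}

As in \cite{BBE,Kn}, the proof starts by integrating parallel Jacobi fields. We use the following fact \cite[Proposition 2.12]{Eb}: if there are no conjugate points and the curvature is bounded below, then every orthogonal Jacobi field bounded on $[0,\infty)$ is stable.

\begin{proof}
Suppose that $k=\min\dim\ker D\ge1$, and let the minimum be attained at $v\in S_pX$. Since $U\ge0\ge S$, the space $\ker D(w)$ consists of the initial values of the orthogonal parallel Jacobi fields along $c_w$.

Let $R_w(t)$ be the Jacobi operator along $c_w$ in a parallel frame. For large $T$, the kernel of $\int_{-T}^TR_v(t)^2dt$ has dimension $k$. For $w$ near $v$, the kernel of $\int_{-T}^TR_w(t)^2dt$ has dimension at most $k$ and contains $\ker D(w)$. So $\ker D$ is a smooth bundle of rank $k$ near $v$.

Put $b=b_v$. For $q$ near $p$ let $w=-\nabla b(q)$, $F=b_w+b_{-w}$ and $P_q=\{F=0\}$. The set $P_q$ is closed and convex. By analyticity it contains every geodesic which meets it twice. A closed convex set is a totally geodesic submanifold, possibly with boundary \cite[Theorem 1.6]{CG}, and here the boundary must be empty. The field $\nabla b$ is tangent to $P_q$. It is parallel along $P_q$, since $b$ is convex on $X$ and affine on $P_q$. Thus $P_q$ splits isometrically as $\R\times C_q$.

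We claim that $T_qP_q=\R w\oplus\ker D(w)$. The right side is the kernel of $\nabla^2F(q)$, so it contains the left side. Conversely, take a short integral curve through $q$ of a smooth section of $\ker D(-\nabla b)$. The flow of $\nabla b$ preserves its length. So the gradient lines of $b$ through this curve stay at bounded distance from $c_w$. On each of them $F$ is convex and bounded, hence constant. This gives $|\nabla F|^2=2\langle\nabla F,\nabla b\rangle=0$ there, so the curve lies in $P_q$. The claim follows.

Let $P=P_p$, with normal bundle $N$. Its rank $m=n-1-k$ is positive, because $\tr D=2h>0$. Choose a smooth unit section $e(q)$ of $\ker D(-\nabla b(q))$, and consider the totally geodesic flat planes
$$\psi_q(t,u)=\exp_q\bigl(-t\nabla b(q)+u\,e(q)\bigr)\subset P_q .$$
Differentiate with respect to $q$ at $p$, in the directions of a basis of $N_p$, and take the $N$-components. This gives fields $Y_1,\dots,Y_m$ along $\psi_p$ which are Jacobi fields along every straight line. The lines $t\mapsto\psi_q(t,u)$ are gradient lines of $-b$, so $Y_i(\cdot,u)$ is stable.

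Along these lines in $P$, the Jacobi equation splits into blocks on $TP$ and $N$. For small $|u|$, the block on $N$ has $\tr U=-\tr S=h$ and $D>0$. So the determinant of $D$ on $N$ is constant along the line, and the proof of Lemma \ref{l:exp}(a) shows that $Y_i(t,u)$ decays exponentially as $t\to\infty$. Apply this for $u=0$ and for one small $u>0$. The Jacobi equation in the variable $u$ then shows that $\nabla_uY_i(t,0)$ decays exponentially as well. By Gronwall's inequality,
$$|Y_i(t,u)|\le Ce^{C|u|-\delta t}\qquad(t\ge0,\ u\in\R).$$

Hence, for small $\alpha>0$, the $Y_i$ are bounded, and so stable, along the ray with initial vector $v_\alpha=\cos\alpha\,v+\sin\alpha\,e(p)$. The trace of $S(v_\alpha)$ on $N_p$ is therefore the derivative of $\log|Y_1\wedge\dots\wedge Y_m|$ in the direction $v_\alpha$. It equals $-h\cos\alpha+c_1\sin\alpha$, with $c_1$ independent of $\alpha$. Since $P=\R\times C_p$, the trace of $S(v_\alpha)$ on $T_pP\cap v_\alpha^\perp$ is $c_2\sin\alpha$, with $c_2$ independent of $\alpha$. Thus
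$$-h=-h\cos\alpha+(c_1+c_2)\sin\alpha$$
for all small $\alpha>0$. This is impossible for $h>0$.
\end{proof}

\section{Harmonicity of manifolds without focal points}\label{s:harm}

Let $X$ have no focal points, and let $h>0$. All previous results apply. The operator $L=-\Delta-\rho^2$ is nonnegative on $L^2(X)$, because it annihilates the positive function $e^{-\rho b_\xi}$. For real $f\in C_c^\infty(X)$ and $z=\ve+i\lambda$ with $\ve>0$, put
$$s=\rho+z,\qquad u=(L+z^2)^{-1}f .$$
By bounded geometry, all derivatives of $u$ lie in $L^2(X)$. We first prove a radiation estimate, using a multiplier identity of Rellich type.

\begin{prop}\label{p:rad}
Let $b$ be a Busemann function, and let $z$ range over a bounded subset of $\{\RE z>0\}$. There are $\eta,C>0$, independent of $z$, such that
\begin{equation}\label{e:rad}
\int_Xe^{(\eta+2\ve)b}\,|\nabla u+su\nabla b|^2\le C .
\end{equation}
\end{prop}

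\begin{proof}
Use the coordinates $\R\times\HH$ of Section \ref{s:reg}. Primes denote $\partial_\tau$, and $\|\cdot\|$ is the norm of $L^2(\HH,dA)$. The function $w=e^{s\tau}u$ satisfies
\begin{equation}\label{e:ode}
w''-2zw'+\Delta_\tau w=-\phi,\qquad\phi=e^{s\tau}f,
\end{equation}
where $\Delta_\tau$ is the Laplacian of $g_\tau$. Writing $d$ for the differential along $\HH$, put
$$q=\int_\HH|dw|^2_{g_\tau}dA,\qquad p=\int_\HH\nabla^2b(\nabla w,\nabla\bar w)\,dA\ge0,\qquad \mathcal E=\|w'\|^2-q .$$
Multiplying \eqref{e:ode} by $\bar w'$ gives
\begin{equation}\label{e:rel}
\mathcal E'=4\ve\|w'\|^2+2p-2\RE\langle\phi,w'\rangle .
\end{equation}

Let $f$ be supported in $\{|\tau|<\tau_1\}$. For $\tau\ge\tau_1$ we have $\mathcal E'\ge4\ve\mathcal E$, while $e^{-2\ve\tau}(\|w'\|^2+q)$ is integrable on $\R$. This forces $\mathcal E\le0$ for $\tau\ge\tau_1$. By \eqref{e:rel},
\begin{equation}\label{e:sign}
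\mathcal E\le2\int\|\phi\|\,\|w'\|\,d\tau\qquad\text{for }\tau\le\tau_1 .
\end{equation}

For $0<\eta\le1$ and $T\ge\tau_1$, define
$$\chi=\min(e^{\eta\tau},e^{\eta(2T-\tau)}),\qquad\|\cdot\|_\chi^2=\iint\chi|\cdot|^2dA\,d\tau,\qquad\NN=1+\|\nabla w\|_\chi .$$
The number $\NN$ is finite. Indeed, \eqref{e:rel} shows that on $[\tau_1,\infty)$ the function $\|w'\|^2$ is integrable and $q\le\|w'\|^2-\mathcal E(\tau_1)$.

Equation \eqref{e:ode} can be written $\Delta w-2sw'=-\phi$, and has no term of order zero. Elliptic estimates on unit balls, with the Poincar\'e inequality, therefore give $\|\nabla^kw\|_\chi\le C_k\NN$ for all $k\ge1$. Here and below, constants are independent of $z$, $\eta$ and $T$.

Put $\omega=\eta+1/\NN$. Call a tensor \emph{small} if its $\chi$-norm is at most $C\omega^\sigma\NN$ for some fixed $\sigma>0$. Suppose that a small tensor has derivatives of every order with $\chi$-norm $O(\NN)$. Then these derivatives are small too, by interpolation. All derivatives of $\phi$ are small.

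Let $w_k=\partial_\tau^kw$. We claim that $B\,dw_k$ is small for every $k\ge0$. The function $w_k$ satisfies \eqref{e:ode} with $\phi$ replaced by
$$\phi_k=\partial_\tau^k\phi+\sum_{j<k}\partial_\tau^{k-1-j}\operatorname{div}(B\,dw_j).$$
By induction on $k$, the function $\phi_k$ is small. Apply \eqref{e:rel} to $w_k$, multiply by $\chi$, and integrate by parts using $|\chi'|\le\eta\chi$. Since $0\le\nabla^2b\le h$, we obtain
$$\|B\,dw_k\|_\chi^2\le C\iint\chi\,\nabla^2b(\nabla w_k,\nabla\bar w_k)\le C\eta\NN^2+C\|\phi_k\|_\chi\NN .$$
This proves the claim.

From $B^{(k)}dw_j=(B^{(k-1)}dw_j)'-B^{(k-1)}dw_{j+1}$ it follows that every $B^{(k)}dw$ is small. By Lemma \ref{l:fin}, $dw$ is small. Together with \eqref{e:sign}, this gives
$$\|\nabla w\|_\chi^2=\int\chi\,(2q+\mathcal E)\,d\tau\le C\omega^{2\sigma}\NN^2+C\NN/\eta .$$
Fix $\eta$ with $C(2\eta)^{2\sigma}\le1/8$. If $\NN\ge1/\eta$, then $\omega\le2\eta$, and the inequality bounds $\NN$. So $\NN$ is bounded independently of $z$ and $T$. Letting $T\to\infty$ yields \eqref{e:rad}.
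\end{proof}

Let $m_f$ be the spectral measure of $L$ associated with $f$.

\begin{prop}\label{p:planch}
The limit $W_f(z)(v)=\lim_{r\to\infty}e^{sr}u(c_v(r))$ exists in $L^2(S_oX)$, and is holomorphic in $z$ for $\RE z>0$. The measure $m_f$ is absolutely continuous, and for almost every $\lambda>0$ its density satisfies
\begin{equation}\label{e:planch}
\frac\pi\lambda\,m_f'(\lambda^2)=\frac1\kappa\lim_{\ve\to0}\|W_f(\ve+i\lambda)\|^2_{L^2(S_oX)} .
\end{equation}
\end{prop}

\begin{proof}
Fix $v_0\in S_oX$ and apply \eqref{e:rad} to $b=b_{v_0}$ and to $b=b_{-v_0}$. The two gradients differ at every point, and $|s|\ge\rho$. Subtracting, we find that $u$ is bounded in $L^2_{loc}$ for bounded $z$. So the Stieltjes transform $\langle u,f\rangle$ of $m_f$ is bounded for bounded $z$, and $m_f$ is absolutely continuous.

Now let $z$, with $\ve>0$, stay in a compact subset of $\{\RE z\ge0\}\setminus\{0\}$. We have
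$$2\ve|\lambda|\,\|u\|_{L^2}^2=|\operatorname{Im}\langle u,f\rangle|,\qquad\|u\|_{L^2}\le\ve^{-2}\|f\|_{L^2}.$$
Together these give $\ve\|u\|_{L^2}^2\le C$. In the notation of the previous proof, $\|u\|^2_{L^2}=\int e^{-2\ve\tau}\|w\|^2d\tau$, and $\int_0^\infty\|w'\|\,d\tau\le C$ by \eqref{e:rad}. Hence $\|w(\tau)\|\le C$ for $\tau\ge0$. That is,
\begin{equation}\label{e:slab}
\int_{\{\tau\le b\le\tau+1\}}e^{2\ve b}|u|^2\le C\qquad(\tau\ge0).
\end{equation}

Let $y\in X$ and $r=d(o,y)$. The direction of $y$ at $o$ makes an angle of at least $\pi/2$ with one of $\pm v_0$. For the corresponding $b$, \eqref{e:ang} at $o$ gives $r-C\le b(y)\le r$. Then \eqref{e:ang} at $y$ gives $|\nabla b-\nabla r|\le Ce^{-\delta r}$. So the function $W=e^{sr}u$ satisfies at $y$
$$e^{-\rho r}|\nabla W|\le Ce^{\ve b}\bigl(|\nabla u+su\nabla b|+e^{-\delta r}|u|\bigr).$$
By \eqref{e:rad} and \eqref{e:slab}, $\int_R^{R+1}\|\partial_rW\|^2_{L^2(S_oX)}dr\le Ce^{-\delta R}$ for large $R$.

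Thus $W(r,\cdot)$ is bounded in $L^2(S_oX)$ for large $r$ and converges exponentially fast, uniformly in $z$. This proves existence and holomorphy of $W_f$. With Lemma \ref{l:exp}(b) it also gives
$$2\ve\|u\|^2_{L^2}=\kappa^{-1}\|W_f(z)\|^2+O(\ve).$$
The left side equals $\int2\ve\,|t+z^2|^{-2}dm_f(t)$. By Fatou's theorem on Poisson integrals, it tends to $\pi m_f'(\lambda^2)/\lambda$ for almost every $\lambda>0$.
\end{proof}

The last step represents the indicator function of a ball by waves issuing from its centre. This idea is borrowed from Krein's approach to inverse problems and from the boundary control method \cite{Be}.

\begin{proof}[Proof of Theorem \ref{t:C}]
By Section \ref{s:rank} it remains to prove harmonicity for $h>0$. Fix a ball $\Omega=B_R(o)$ and a real $f\in C_c^\infty(\Omega)$, and put
$$k(z)=\int_Xf\varphi_{\rho+z}.$$
This entire function is even, by \eqref{e:even}, and has exponential type less than $R$. It decays rapidly on the imaginary axis, as one sees by replacing $f$ with $L^jf$. By the Paley--Wiener theorem, $k(z)=\int\check k(t)\cosh(tz)\,dt$ for a real even function $\check k\in C_c^\infty(-R,R)$. Define
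$$f_1=\int\check k(t)\cos(t\sqrt L)\,\delta_o\,dt .$$
By finite propagation speed, $f_1\in C_c^\infty(\Omega)$, and $\int f_1\psi=k(z)\psi(o)$ whenever $L\psi=-z^2\psi$. In particular,
\begin{equation}\label{e:f1}
\int_Xf_1e^{-(\rho+z)b_v}=k(z)\quad\text{for all }v\in S_oX,\qquad\int_Xf_1=k(-\rho)=\int_Xf .
\end{equation}

For large real $z$, Proposition \ref{p:green} gives $W_f(z)(v)=\gamma(s)\int fe^{-sb_v}$, and likewise for $f_1$. By \eqref{e:f1}, $W_{f_1}(z)$ is the constant function whose value is the mean of $W_f(z)$ over $S_oX$. By holomorphy this holds whenever $\RE z>0$. So $\|W_{f_1}(z)\|\le\|W_f(z)\|$, and \eqref{e:planch} yields $\|f_1\|_{L^2}\le\|f\|_{L^2}$.

Both functions are supported in $\Omega$ and have the same integral. Therefore
$$\|f_1-1_\Omega\|_{L^2}\le\|f-1_\Omega\|_{L^2}.$$
Let $f\to1_\Omega$ in $L^2$. Then $f_1\to1_\Omega$, and \eqref{e:f1} shows that $\int_\Omega e^{-sb_v}$ is independent of $v\in S_oX$. Differentiating in $R$, we get the same for $\int_{\partial\Omega}e^{-sb_v}$.

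On $\partial\Omega$ the function $b_v$ attains its minimum $-R$ only at $c_v(R)$. Its Hessian there is $E=(A_v'A_v^{-1})(R)-S(\phi^Rv)$. The Wronskian identity $S_v(R)^*EA_v(R)=\id$ gives $\det E=e^{hR}/\det A_v(R)$. By Laplace's method,
$$\int_{\partial\Omega}e^{-sb_v}\sim e^{sR}\Bigl(\frac{2\pi}s\Bigr)^{(n-1)/2}\bigl(e^{-hR}\det A_v(R)\bigr)^{1/2}\qquad(s\to\infty).$$
Hence $\det A_v(R)$ is independent of $v\in S_oX$. Since $o$ and $R$ are arbitrary, $X$ is harmonic.
\end{proof}

\begin{rmk}
Once $X$ is known to have rank one and Ricci curvature bounded below, the absence of focal points enters only through the inequality $\nabla^2b\ge0$ in Proposition \ref{p:rad}. A proof of \eqref{e:rad} without this inequality would give harmonicity in Theorem \ref{t:B} for even $n$ as well.
\end{rmk}

\begin{thebibliography}{KiPa}
\bibitem[An]{An} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
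\bibitem[BBE]{BBE} W. Ballmann, M. Brin, P. Eberlein, \emph{Structure of manifolds of nonpositive curvature I}, Ann. of Math. 122 (1985).
\bibitem[Be]{Be} M. I. Belishev, \emph{Boundary control in reconstruction of manifolds and metrics (the BC method)}, Inverse Problems 13 (1997).
\bibitem[BFL]{BFL} Y. Benoist, P. Foulon, F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992).
\bibitem[BCG]{BCG} G. Besson, G. Courtois, S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).
\bibitem[Bo]{Bo} J. Bolton, \emph{Conditions under which a geodesic flow is Anosov}, Math. Ann. 240 (1979).
\bibitem[CS]{CS} P. Castillon, A. Sambusetti, \emph{On asymptotically harmonic manifolds of negative curvature}, arXiv:1203.2482.
\bibitem[CG]{CG} J. Cheeger, D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).
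\bibitem[Eb]{Eb} P. Eberlein, \emph{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973).
\bibitem[Es]{Es} J.-H. Eschenburg, \emph{Horospheres and the stable part of the geodesic flow}, Math. Z. 153 (1977).
\bibitem[FL]{FL} P. Foulon, F. Labourie, \emph{Sur les vari\'et\'es compactes asymptotiquement harmoniques}, Invent. Math. 109 (1992).
\bibitem[He]{He} J. Heber, \emph{On harmonic and asymptotically harmonic homogeneous spaces}, Geom. Funct. Anal. 16 (2006).
\bibitem[HKS]{HKS} J. Heber, G. Knieper, H. Shah, \emph{Asymptotically harmonic spaces in dimension 3}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.
\bibitem[KNP]{KNP} J. Kim, P.-A. Nagy, J. H. Park, \emph{Higher order obstructions to Riccati-type equations}, arXiv:2407.16915.
\bibitem[KiPa]{KiPa} S. Kim, J. H. Park, \emph{Two theorems on the intersections of horospheres in asymptotically harmonic spaces}, arXiv:2206.12890.
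\bibitem[Kn]{Kn} G. Knieper, \emph{New results on noncompact harmonic manifolds}, Comment. Math. Helv. 87 (2012).
\bibitem[KP1]{KP1} G. Knieper, N. Peyerimhoff, \emph{Geometric properties of rank one asymptotically harmonic manifolds}, J. Differential Geom. 100 (2015); arXiv:1307.0629.
\bibitem[KP2]{KP2} G. Knieper, N. Peyerimhoff, \emph{Harmonic functions on rank one asymptotically harmonic manifolds}, J. Geom. Anal. 26 (2016); arXiv:1404.4290.
\bibitem[Le]{Le} F. Ledrappier, \emph{Harmonic measures and Bowen--Margulis measures}, Israel J. Math. 71 (1990).
\bibitem[Mo]{Mo} V. Moretti, \emph{Proof of the symmetry of the off-diagonal heat-kernel and Hadamard's expansion coefficients in general $C^\infty$ Riemannian manifolds}, Comm. Math. Phys. 208 (1999).
\bibitem[Mor]{Mor} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. 80 (1958).
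\bibitem[Ni]{Ni} Y. Nikolayevsky, \emph{Two theorems on harmonic manifolds}, Comment. Math. Helv. 80 (2005).
\bibitem[SS]{SS} V. Schroeder, H. Shah, \emph{On 3-dimensional asymptotically harmonic manifolds}, arXiv:0710.0740.
\bibitem[Zi]{Zi} A. M. Zimmer, \emph{Compact asymptotically harmonic manifolds}, J. Mod. Dyn. 6 (2012); arXiv:1205.2271.
\end{thebibliography}

\end{document}
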